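\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{te}{Theorem}
\newtheorem{lem}[te]{Lemma}
\newtheorem{pr}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{qu}[te]{Question}

\def\R{{\mathbb R}}
\def\Pc{{\mathcal P}}
\def\Tc{{\mathcal T}}
\def\Dec{\operatorname{Dec}}
\def\diam{\operatorname{diam}}
\def\les{\lessapprox}
\def\ges{\gtrapprox}

\begin{document}
\title[Decouplings into square caps]{Decouplings into square caps for smooth surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the sharp exponent of $l^p$ decoupling into caps of dimensions $\delta^{1/2}\times\delta^{1/2}\times\delta$ for all smooth surfaces in $\R^3$ and all $2\le p\le4$, with no assumption on curvature. This characterizes the surfaces that satisfy the Bourgain--Demeter inequality. The torus and all small perturbations of the cone are among them.
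\end{abstract}
\maketitle

\section{Background and the main result}

Let
$$S=\{(\xi,g(\xi)):\;\xi\in\Omega\}$$
be the graph of a $C^\infty$ function on an open set $\Omega\subset\R^2$, and let $Q\subset\Omega$ be compact. For small $\delta>0$ we tile the plane with squares $q$ of side $\delta^{1/2}$. To each square meeting $Q$ we attach the cap
$$\tau_q=\{(\xi,\xi_3):\;\xi\in2q,\;|\xi_3-g(\xi)|\le2\delta\}.$$
Let $\Dec_p(Q,\delta)$ be the best constant in the inequality
$$\Big\|\sum_qf_q\Big\|_{L^p(\R^3)}\le\Dec_p(Q,\delta)\Big(\sum_q\|f_q\|_{L^p(\R^3)}^p\Big)^{1/p},$$
where each $f_q$ has Fourier support in $\tau_q$. Bourgain and Demeter proved the following in \cite{BD1}, \cite{BD2}.

\begin{te}\label{BD}
If the Gaussian curvature of $S$ does not vanish, then
\begin{equation}\label{ideal}
\Dec_p(Q,\delta)\lesssim_\epsilon(\delta^{-1})^{\frac12-\frac1p+\epsilon},\qquad2\le p\le4.
\end{equation}
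The constant depends on $g$ only through its $C^3$ norm and a lower bound for $|\det D^2g|$.
\end{te}

When the curvature vanishes, one may replace the squares with larger boxes that are still essentially flat. Bourgain, Demeter and Kemp \cite{BDK} did this for analytic surfaces of revolution. Li and Yang \cite{LY} then did it for all smooth surfaces, and Guth, Maldague and Oh \cite{GMO} found an $l^2$ version.

The last section of \cite{BDK} raises the opposite problem, of finding the \emph{smallest} boxes for which a given surface has $l^4$ decoupling. The caps $\tau_q$ mark the limit. Indeed, a bump function on the $\delta$-neighborhood of $S$ shows that $l^4$ decoupling into $N$ boxes of equal volume, with constant $\delta^{-\epsilon}N^{1/4}$, forces $N\lesssim\delta^{-1-4\epsilon}$. It was conjectured in \cite{BDK} that the cone attains this limit, that is, satisfies \eqref{ideal}. Demeter, Guth and Wang \cite{DGW} proved this using the square function estimate of Guth, Wang and Zhang \cite{GWZ}. They also pointed out that the exponential sums in the Gauss circle problem involve perturbations of the cone. Further small cap decouplings are known for the cone \cite{MG} and the paraboloid \cite{GMO2}.

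Here we treat all smooth surfaces. There turn out to be exactly two obstructions to \eqref{ideal}. The first is a large flat piece. Call a parallelogram $R$ \emph{$\delta$-flat} if $g$ is within $\delta$ of an affine function on $R$, and put
$$F(Q,\delta)=\sup\{\delta^{-1}|R|^2:\;R\subset Q\text{ is $\delta$-flat}\}.$$
The second is a large family of parallel segments close to $S$. For $h=(h',h_3)\in\R^2\times\R$, let $E(h,\delta)$ be the set of those $\xi$ for which
$$\xi+sh'\in Q\quad\text{and}\quad|g(\xi+sh')-g(\xi)-sh_3|\le\delta\qquad\text{for }0\le s\le1.$$
Put
$$L(Q,\delta)=\sup_h\;\delta^{-1/2}|h'|\,|E(h,\delta)|,\qquad T(Q,\delta)=F(Q,\delta)+L(Q,\delta).$$

\begin{te}[Main result]\label{main}
Let $Q'\subset\Omega$ be a compact neighborhood of $Q$, and let $2\le p\le4$. Then
$$\big(\delta^{-1}T(Q,\delta)\big)^{\frac12-\frac1p}\lesssim\Dec_p(Q,\delta)\lesssim_\epsilon\delta^{-\epsilon}\Big(\delta^{-1}\sup_{\delta\le\eta\le1}T(Q',\eta)\Big)^{\frac12-\frac1p}.$$
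Consequently, for $\nu\ge0$ and $2<p\le4$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\Dec_p(Q,\delta)\lesssim_{Q,\epsilon}\delta^{-(1+\nu)(\frac12-\frac1p)-\epsilon}$ for all compact $Q\subset\Omega$ and $\epsilon>0$.
\item[(ii)] $T(Q,\delta)\lesssim_{Q,\epsilon}\delta^{-\nu-\epsilon}$ for all compact $Q\subset\Omega$ and $\epsilon>0$.
\end{enumerate}
\end{te}

The case $\nu=0$ characterizes the surfaces satisfying \eqref{ideal}. It shows that the curvature hypothesis in Theorem \ref{BD} can be relaxed considerably.

\begin{co}\label{jet}
Assume that for each $\xi\in\Omega$ and each unit vector $v$, some derivative of $\partial_vg$ of order one or two is nonzero at $\xi$. Then \eqref{ideal} holds.
\end{co}

The hypothesis says that $S$ nowhere agrees to third order with a cylinder. It holds for the torus, for the cone, and for their smooth $C^3$-small perturbations. No weaker condition on $3$-jets suffices, because $L(Q,\delta)\gtrsim\delta^{-1/2}$ for cylinders. For the surfaces studied in \cite{BDK} the answer is explicit.

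\begin{co}\label{rev}
Let $g(\xi)=\gamma(|\xi|)$ and $Q=\{\frac12\le|\xi|\le2\}$, with $\gamma$ real analytic and nonconstant on $[\frac12,2]$. Let $m$ be the largest order of vanishing of $\gamma-\gamma(r_0)$ at a point $r_0\in[\frac12,2]$, and let $\nu=\max(0,1-\frac3m)$. Then for $2\le p\le4$
$$\delta^{-(1+\nu)(\frac12-\frac1p)}\lesssim\Dec_p(Q,\delta)\lesssim_\epsilon\delta^{-(1+\nu)(\frac12-\frac1p)-\epsilon}.$$
\end{co}

Decoupling first into maximal flat boxes and then into squares loses a power of $\delta$, already for the cone. We instead prove an $L^4$ square function estimate with respect to boxes that are either flat or, after rescaling, of nonzero curvature. These boxes are strung along algebraic curves, which limits the number of them that can share a difference vector. This is what makes it possible to estimate the square function sharply.

Several ideas are borrowed. The reduction to polynomials, the sorting by the size of $\det D^2g$ and the repeated approximation by cylinders come from \cite{LY}. Deriving a square function estimate in $\R^3$ from the planar one, through rescaling and the overlap of difference sets, is the strategy of \cite{GWZ}. Differences of separated sectors of the cone are also used in \cite{CDW}. The passage from a square function to small caps goes back to \cite{DGW}.

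\section{The lower bound and some reductions}

We begin with the lower bound. Take points $\zeta$ in the interiors of distinct caps, and test with the functions $\pm e^{2\pi ix\cdot\zeta}\chi(x/X)$, where $\widehat\chi\in C_c^\infty$ and $X\to\infty$. Suppose that the points form $M$ translates of an arithmetic progression of rank at most two, with $n$ elements. Khintchine's inequality and the size of the Dirichlet kernel give
$$\Dec_p(Q,\delta)^p\gtrsim\frac{M^{p/2}n^{p-1}}{Mn}=(Mn^2)^{\frac p2-1}.$$
A $\delta$-flat $R$ contains a rectangular grid of spacing $2\delta^{1/2}$ with $n\gtrsim|R|/\delta$ points. We lift it to the approximating plane and take $M=1$. Next, given $h$, choose a maximal set of points $\xi\in E(h,\delta)$ for which the segments $[\xi,\xi+h']$ are $2\delta^{1/2}$-separated. Each segment carries $n\sim1+\delta^{-1/2}|h'|$ points at spacing $2\delta^{1/2}$, which we lift to $(\xi,g(\xi))+[0,1]h$. Maximality gives $M\gtrsim|E(h,\delta)|/(n\delta)$. These two examples prove the lower bound in Theorem \ref{main}.

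\medskip

For the upper bound, we allow the caps to be enlarged by a fixed factor. If $U$ is a set of squares, write $f_U=\sum_{q\in U}f_q$ and let $D(U)$ be the best constant in
$$\|f_U\|_4^4\le\delta^{-1}D(U)\sum_{q\in U}\|f_q\|_4^4.$$
For a planar region $U$, the same notation refers to the squares centered in $U$. We will prove the following.

\begin{pr}\label{poly}
Let $g$ be a polynomial of degree at most $k$, $k\ge2$, with $O(1)$ coefficients. Put $\Tc=1+\sup_{\delta\le\eta\le1}T([-C,C]^2,\eta)$, with $C$ a large constant. Then $D([-1,1]^2)\lesssim_{k,\epsilon}\delta^{-\epsilon}\Tc$.
\end{pr}

To deduce Theorem \ref{main}, cut $Q$ into squares of side $r=\delta^\epsilon$. By the triangle inequality we may consider just one of them, at the cost $r^{-O(1)}$. On its $C$-fold dilate, $g$ is within $\delta$ of its Taylor polynomial of degree $k\ge1/\epsilon$. Subtract the linear terms and rescale by $(\xi,\xi_3)\mapsto(\xi/r,\xi_3/r^2)$. We are now in the setting of Proposition \ref{poly} at scale $\delta/r^2$, with $\Tc\lesssim r^{-2}\sup_{\delta\le\eta\le1}T(Q',\eta)$. This settles $p=4$. The case $p=2$ is orthogonality. For the other $p$, interpolate the operator $(F_q)\mapsto\sum_qF_q*\chi_q$, where $\widehat{\chi_q}$ is a bump equal to $1$ on $\tau_q$.

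\medskip

Until the end of Section \ref{cases}, $g$ is as in Proposition \ref{poly}. Fix a small $\kappa>0$, put $\lambda=\delta^\kappa$, and assume that $\delta$ is small. We write $X\les Y$ if $X\lesssim\lambda^{-C}Y$, with an exponent $C$ that depends only on $k$. The multiplicative constant may also depend on $\kappa$, so $(\log\frac1\delta)^{O_\kappa(1)}\les1$. Our goal is
$$D([-1,1]^2)\les\Tc.$$
In particular, we may always split the squares into $\les1$ sets and keep just one.

We will need three known results besides Theorem \ref{BD}. The first is flat decoupling, which follows by interpolation between $L^2$ and $L^\infty$:
\begin{equation}\label{flat}
D(U)\lesssim\delta\,(\#U)^2.
\end{equation}
The second is the inequality of Fefferman and C\'ordoba \cite{Fe}, \cite{Co}. Let $|A''|\sim\mu$ on an interval, and let $J$ range over disjoint subintervals of length $\rho$. If $F_J$ has Fourier support in $\{(s,t,z):s\in CJ,\;|z-A(s)|\lesssim\mu\rho^2\}$, then
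\begin{equation}\label{CF}
\Big\|\sum_JF_J\Big\|_4^4\lesssim\Big\|\sum_J|F_J|^2\Big\|_2^2.
\end{equation}
The third is Theorem 3.2 in \cite{LY}.

\begin{lem}\label{LY}
There is $c=c(k)>0$ with the following property. Let $\phi$ be a polynomial of degree at most $k$ with $O(1)$ coefficients and no terms of degree at most one. If the coefficients of $\det D^2\phi$ are at most $\sigma<1$ in absolute value, then in suitable rotated coordinates $\phi=A(s)+\sigma^cB(s,t)$, where $A$ and $B$ are polynomials with $O(1)$ coefficients.
\end{lem}

The \emph{thickness} $\eta(R)$ of a parallelogram $R$ is the least $\eta$ for which $R$ is $\eta$-flat. The \emph{coordinates of $R$} are affine coordinates in which $R=[-1,1]^2$, and $|v|_R$ is the length of a vector in these coordinates. Let $g_R$ be $g/\eta(R)$, written in the coordinates of $R$ and stripped of its terms of degree at most one. Its largest coefficient has size $\sim1$. Errors in identities between polynomials are measured on the coefficients.

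An important role will be played by the function
$$\psi_h(\xi)=h_3-\nabla g(\xi)\cdot h'.$$
If $q,q'\subset CR$ and $h\in\tau_q-\tau_{q'}$, then the bound on $g_R$ shows that
\begin{equation}\label{psi}
|\psi_h|\lesssim\eta(R)+\delta\;\text{ on }CR,\qquad CR\subset E\big(h,O(\eta(R)+\delta)\big).
\end{equation}
All our parallelograms will lie in a bounded region, and $E$ is taken relative to $[-C,C]^2$.

\begin{lem}\label{osc}
Let $\Gamma$ be a segment, or the graph of a smooth algebraic function of bounded degree. Let $\Psi$ be a real smooth algebraic function of bounded degree on $\Gamma$. If $|\Psi|\lesssim e$ on each member of a boundedly overlapping family of subarcs, then the oscillations of $\Psi$ on these arcs have sum $O(e)$.
\end{lem}

\begin{proof}
The curve $\Gamma$ splits into $O(1)$ arcs on which $\Psi$ is monotone.
\end{proof}

Our last tool estimates square functions. Let $\Pc$ be a family of disjoint sets of squares, and put $\Delta_P=\bigcup_{q,q'\in P}(\tau_q-\tau_{q'})$. Suppose that for each $P$, every $h\in\Delta_P$ is given one of $\Lambda$ \emph{labels}. Suppose also that if $h$ has label $i$ then $h'\in H_{P,i}$, a parallelogram that is centered at the origin and contains $B(0,\delta^{1/2})$. We call \emph{tiles} the translates of $H_{P,i}$ in a fixed tiling of the plane. A pair $(P,c)$, with $c$ a tile, is \emph{active} for $(h,i)$ if $h$ has label $i$ for $P$, and $h\in\tau_q-\tau_{q'}$ for some $q,q'\in P$ with $q$ centered in $c$.

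\begin{lem}\label{count}
Let $m_i$ be the maximum over $h$ of the number of pairs active for $(h,i)$. Let $D_i$ be the maximum of $D(P\cap Cc)$ over the tiles $c$ of label $i$. Then
$$\Big\|\sum_P|f_P|^2\Big\|_2^2\lesssim\Lambda^2\delta^{-1}\max_i(m_iD_i)\sum_q\|f_q\|_4^4.$$
\end{lem}

\begin{proof}
At the point $h$, the Fourier transform of $\sum_P|f_P|^2$ is the sum of the transforms of $f_{P\cap c}\overline{f_{P\cap Cc}}$ over all $i$ and all pairs active for $(h,i)$. Apply Cauchy--Schwarz, Plancherel and H\"older, and use the bounded overlap of the sets $Cc$.
\end{proof}

\section{A decomposition based on Gaussian curvature}

We first sort the squares by the size of $K=\det D^2g$. If $K\equiv0$, we declare $[-1,1]^2$ to be the only \emph{sector} and put $M=1$. Otherwise write
$$K(x,y)=c(x)\prod_l(y-y_l(x)),$$
and let $Y$ range over $0$ and the functions $(y_l+y_{l'})/2$. The functions $c$, $Y$, $Y''$ and $Y-y_l$ are algebraic of bounded degree. Thus on any disc avoiding a certain set of $O(1)$ complex numbers, each branch is holomorphic, and is either identically zero or free of zeros. A nonconstant branch takes each value $O(1)$ times. By the distortion theorem for multivalent functions without zeros \cite[Chapter 5]{Ha}, the modulus of each branch is comparable to a constant on the concentric disc of half the radius.

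Apart from $O(1)$ intervals of length $\delta^{1/2}$, we can cover $[-1,1]$ with $O(\log\frac1\delta)$ intervals $I$ at distance at least $20|I|$ from the exceptional set. Consider a square with center $(x,y)$, $x\in I$. Among $0$ and the functions $\operatorname{Re}y_l$, let $Y$ be the one whose value at $x$ is closest to $y$. Since $K$ is real, $Y$ is one of the branches above. Since $|Y(x)|\le2$, Cauchy's estimates give $|Y^{(j)}|\lesssim|I|^{-j}$ on $2I$. We discard the square if $|y-Y(x)|\le\delta^{1/2}$. Otherwise $|y-Y(x)|\sim b$ for a dyadic $b$, and the choice of $Y$ gives
\begin{equation}\label{Ksize}
|K(x,y)|\sim|c(x)|\prod_l\big(b+|Y(x)-y_l(x)|\big).
\end{equation}

Fix $I$, $Y$ and $b$. If $|Y''||I|^2\lesssim b$, let $M=1$ and $J=I$. If not, cut $I$ into $M\gg1$ equal intervals $J$ with $|Y''||J|^2\sim b$. The sectors are the parallelograms
$$\Pi=\{(x,y):\;x\in J,\;|y-Y(x_J)-Y'(x_J)(x-x_J)|\le Cb\},$$
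where $x_J$ is the center of $J$. Each square is assigned to a sector containing its center. The sets $C\Pi$ have bounded overlap. Also $M\lesssim b^{-1/2}$, and hence
\begin{equation}\label{sumdiam}
\sum_\Pi\diam\Pi\lesssim1.
\end{equation}
We discard the sectors of width less than $\delta^{1/2}$. Altogether $\les\delta^{-1/2}$ squares have been discarded, and their contribution is acceptable by \eqref{flat}. By \eqref{Ksize}, the center $\xi$ of a square assigned to $\Pi$ satisfies
\begin{equation}\label{Kconst}
\sup_{C\Pi}|K|\lesssim|K(\xi)|.
\end{equation}

\medskip

Next, we grow a tree of parallelograms, called \emph{cells}, with the sectors as generation zero. A cell $R$ is \emph{flat} if $\eta(R)\le\lambda^{-k-1}\delta$. It is \emph{curved} if it is not flat and $\sup_{[-1,1]^2}|\det D^2g_R|\ge\lambda^{C_0}$. Flat and curved cells are the \emph{leaves} of the tree. If $C_0=C_0(k)$ is large enough, then Lemma \ref{LY} shows that on any other cell
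\begin{equation}\label{cyl}
g_R=A(s)+O(\lambda^{k+1}),\qquad\sup_{[-1,1]}|A''|\sim1,
\end{equation}
in suitable linear coordinates $(s,t)$. We call such a cell \emph{cylindrical}. The children of a cylindrical sector are the sets $\{s\in J,\;|t|\le C_1\}$, with $J$ ranging over consecutive intervals of length $\lambda$. The constant $C_1$ is chosen below.

On an interval of length $\lambda$, the distance from $A$ to the affine functions lies between $c\lambda^k$ and $C\lambda^2$. So a child $R'$ of $R$ satisfies
\begin{equation}\label{child}
\lambda^k\eta(R)\lesssim\eta(R')\lesssim\lambda^2\eta(R),\qquad g_{R'}=A_*(s)+O(\lambda),
\end{equation}
the latter in the coordinates of $R'$. If $R'$ is again cylindrical, comparing \eqref{cyl} with \eqref{child} shows that a shear $s\mapsto s+O(\lambda)t$ puts $g_{R'}$ in the form \eqref{cyl}. We define its children by cutting the sheared variable into intervals of length $\lambda$, keeping the range of $t$. By \eqref{child} there are $O(1/\kappa)$ generations.

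Squares are passed to children according to their centers, and cells that receive none are dropped. A square assigned to a cell $R$ lies in $CR$. This is clear for sectors. Assume it for a cylindrical $R$, and let $\sigma$ be the $s$-component of a vector of Euclidean length $\delta^{1/2}$. The second differences of $g$ along this vector are $O(\delta)$. So those of $A$ with step $\sigma$ are $O(\lambda^{k+1})$, which forces $\sigma^2\lesssim\lambda^{k+1}$. Thus $|\sigma|\ll\lambda$, and the claim follows for the children.

We now prune the tree. Outside an $O(\lambda)$-neighborhood of the real parts of the roots of $A''$, the range of $s$ is covered by $O(\log\frac1\delta)$ intervals on whose tenfold dilates
\begin{equation}\label{mu}
|A''|\sim\mu\gtrsim\lambda^{k-2},
\end{equation}
with $\mu$ depending on the interval. So the children of a cell fall into $O(\log\frac1\delta)$ classes. Each class consists either of one child, or of every tenth child in one such interval. Sort the squares by the sequence of classes they pass through, and by the type of their leaf. There are $\les1$ possibilities, so we may assume the following. Each cell has only one class of children, and all leaves have the same generation and the same type. Fixed dilates of the cells of one generation then have bounded overlap.

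\medskip

Finally, we need curves that cross all the cells. We claim that there are curves $\Gamma_1,\dots,\Gamma_k$ of length $O(1)$, as in Lemma \ref{osc}, with this property in the coordinates of each cylindrical sector $\Pi$.
\begin{itemize}
\item[$(*)$] A line that meets $\Pi$ and makes an angle $O(\lambda)$ with the $t$-axis crosses each $\Gamma_i$ at an angle $\gtrsim1$. The crossing points have $|t|\le C_1/2$ and are $\gtrsim1$ apart.
\end{itemize}
If $M=1$, take segments of the lines $t=i$. If $M>1$ and, say, $Y''>0$, take the graphs of $Y-iC'b$ over $2I$, with $C'$ large. In the coordinates of $\Pi$ they are convex curves with curvature $\sim1$ near $\Pi$, and they lie below $\Pi$ at distance $\gtrsim1$. Start from a point of $\Pi$, and follow the line in a direction in which the vertical coordinate does not increase. It crosses each curve within bounded distance. The angle is $\gtrsim1$, since the convex region above the curve contains a unit disc around the starting point. This proves $(*)$ for large $C_1$.

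\section{A square function estimate}

From now on $f$ is the sum of the $f_q$ that were kept, $f_R$ is the sum over the squares assigned to the cell $R$, and $\Pc$ is the family of leaves.

\begin{pr}\label{sq}
We have $\displaystyle\|f\|_4^4\les\Big\|\sum_{P\in\Pc}|f_P|^2\Big\|_2^2$.
\end{pr}

\begin{proof}
Let $R$ be cylindrical. For an interval $J$ of length $\sigma\in\{\lambda,2\lambda,4\lambda,\dots\}$ in the dyadic grid generated by the children, let $f_{R,J}$ be the sum of the $f_{R'}$ over the children lying above $J$. Write $J\sim J'$ if the two intervals have equal length, are not adjacent, and have adjacent parents. The Whitney decomposition gives
$$|f_R|^2=\sum_{R'\text{ child of }R}|f_{R'}|^2+W_R,\qquad W_R=\sum_{J\sim J'}f_{R,J}\overline{f_{R,J'}}.$$
We claim that, with $R$ ranging over one generation,
\begin{equation}\label{W}
\Big\|\sum_RW_R\Big\|_2^2\lesssim\Big(\log\frac1\delta\Big)^{C}\max_\sigma\sum_R\sum_{|J|=\sigma}\|f_{R,J}\|_4^4.
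\end{equation}

If $W_R\ne0$, then the children of $R$ lie above an interval as in \eqref{mu}. Fix $\sigma$ and the dyadic size of $e=\mu\sigma^2\eta(R)$. Let $h$ belong to the Fourier support of $f_{R,J}\overline{f_{R,J'}}$. Then the $s$-component of $h'$ is $s_1-s_2$, with $s_1$ close to $J$, $s_2$ close to $J'$ and $|s_1-s_2|\sim\sigma$. Since $R$ is not flat, \eqref{cyl} gives
$$\psi_h(s,t)/\eta(R)=A(s_1)-A(s_2)-A'(s)(s_1-s_2)+O(\lambda^{k+1}).$$
The error is much smaller than $\mu\sigma^2\gtrsim\lambda^k$. By $(*)$, the curve $\Gamma_1$ has an arc in $CR$ along which $s$ stays within $\sigma$ of $J$ and varies by $\sim\sigma$. On this arc $|\psi_h|\lesssim e$, and the oscillation of $\psi_h$ is $\gtrsim e$. These arcs have bounded overlap as $R$, $J$ and $J'$ vary. By Lemma \ref{osc}, each $h$ belongs to only $O(1)$ of the Fourier supports. Now \eqref{W} follows from Plancherel and H\"older.

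Let $S_j$ be the best constant in $\|f_R\|_4^4\le S_j\|\sum_P|f_P|^2\|_2^2$, where $R$ has generation $j$ and $P$ ranges over the leaves descending from $R$. For the last generation $S_j=1$. For earlier ones, \eqref{cyl} and \eqref{mu} allow us to apply \eqref{CF} to the children:
$$\|f_R\|_4^4\lesssim\Big\|\sum_{R'}|f_{R'}|^2\Big\|_2^2=\Big\|\sum_P|f_P|^2+\sum_{R''}W_{R''}\Big\|_2^2.$$
Here $R''$ ranges over the cylindrical cells that are proper descendants of $R$. Apply \eqref{W} in each generation $i>j$, and estimate $\|f_{R'',J}\|_4^4$ using $S_i$. For fixed $i$ and $\sigma$, different pairs $(R'',J)$ involve disjoint sets of leaves. By positivity, the resulting terms add up to at most $S_i\|\sum_P|f_P|^2\|_2^2$. Hence
$$S_j\lesssim\Big(\log\frac1\delta\Big)^C\max_{i>j}S_i,$$
and $S_j\les1$ for all $j$. Finally, \eqref{CF} applied to the plane curve $y=Y(x)$ gives $\|f\|_4^4\lesssim\|\sum_\Pi|f_\Pi|^2\|_2^2$. One more application of the same argument ends the proof.
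\end{proof}

It remains to prove that
\begin{equation}\label{goal}
\Big\|\sum_{P\in\Pc}|f_P|^2\Big\|_2^2\les\delta^{-1}\Tc\sum_q\|f_q\|_4^4.
\end{equation}
Here too we may split the squares into $\les1$ sets. So we assume that the leaves have comparable diameters, comparable widths and comparable values of $\eta(P)+\delta$.

\section{Separating the leaves}

Call a family of linear forms $(\ell_P)_{P\in\Pc}$ on $\R^2$ \emph{separating} if
$$\sum_{P:\;h\in\Delta_P}|\ell_P(h')|\les1\qquad\text{for all }h\in\R^3.$$
This property survives linear combinations with coefficients $\les1$, which may depend on $P$. It also survives the removal of squares. In this section, forms and Hessians are measured in the coordinates of $P$, while $|v|$ is Euclidean length. Put $C_2=10(C_0+1)$.

\begin{lem}\label{sep}
Let $\xi_P\in P$ be arbitrary points. There are $\theta\in\{1,\lambda^{C_2}\}$ and vectors $v_P$, with $|v_P|_P\sim1$ and $\sum_P|v_P|\les1$, such that the following hold.
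\begin{enumerate}
\item[(a)] There is a separating family $\ell'_P$ of norm $O(1)$ with $|\ell'_P(v_P)|\gtrsim\theta$.
\item[(b)] If the leaves are curved, there is a separating family
$$\ell_P=D^2g_P(\xi_P)(v_P,\cdot)+O\big((\theta\lambda^{C_0+1})^{10}\big).$$
\item[(c)] Either $\sum_P\diam P\les1$, or each $P$ has width $\gtrsim\eta(P)^{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume first that the generation of the leaves exceeds $C_2$, and take $\theta=1$. By \eqref{child}, $\eta(P)\ge\delta$. By $(*)$, in the coordinates $(s,t)$ of $P$ each $\Gamma_i$ crosses $P$ as a graph over $s$ with slope $O(\lambda^{C_2})$. Let $v_P$ be half of the chord of $\Gamma_1$ across $P$. Then $v_P=e_s+O(\lambda^{C_2})$ and $\sum|v_P|\lesssim1$.

Choose any $s_P\in[-1,1]$, and let $(s_P,t_i)$ be the corresponding point of $\Gamma_i$. The increment of $\psi_h/\eta(P)$ along the arc of $\Gamma_i$ above $[s_P,s_P+\lambda^{C_2}]$ is a linear form in $h'$. These forms are separating, by \eqref{psi} and Lemma \ref{osc}. Dividing by $-\lambda^{C_2}$, we get separating forms
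$$D^2g_P(s_P,t_i)(e_s,\cdot)+O(\lambda^{C_2}).$$
The Hessian is a polynomial in $t$ of degree less than $k$, and the $k$ nodes $t_i$ are separated. Lagrange interpolation therefore allows us to replace $t_i$ with any $t\in[-1,1]$. The point $\xi_P$ gives (b). A point where $|A_*''|\sim1$ in \eqref{child} gives (a).

For (c), let $z$ be a vector with $|z|_P=1$ and with $|z|$ comparable to the width of $P$. Then $|\partial_z^2g_P|\lesssim|z|^2/\eta(P)$. If this is small, then \eqref{child} shows that $z$ has small $s$-component. In that case $z$ is transverse to $v_P$ in the coordinates of $P$, so $\diam P\sim|v_P|$.

Assume next that the generation is at most $C_2$, and take $\theta=\lambda^{C_2}$. Each sector has $\les1$ leaves, so \eqref{sumdiam} gives (c) and the bound on $\sum|v_P|$. If $M=1$, every family of bounded forms is separating and we are done. If $M>1$, let $v_P$ be tangent at $\xi_P$ to a curve $y=Y(x)+\text{const}$. When $h\in\Delta_P$, the function $(h_2-Y'(x)h_1)/b$ is $O(1)$ on the interval $J$ that defines the sector of $P$. Its oscillation there is $\sim|h_1|/|J|$. By Lemma \ref{osc}, the forms $\ell'_P=h_1/|J|$ are separating, and they satisfy (a).

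To get (b), fix a large exponent $C$. There is a set of $\les1$ curves $y=Y(x)+\text{const}$ such that each $\xi_P$ is within $\lambda^C$ of one of them, in the coordinates of $P$. As before, the increments of $\psi_h/\eta(P)$ along arcs of length $\lambda^C$ of these curves are separating. Dividing by $-\lambda^C$ gives the required forms.
\end{proof}

We use this to put curved leaves in a normal form.

\begin{lem}\label{normal}
Assume that the leaves are curved. After splitting the squares into $\les1$ sets, we can replace each leaf $P_0$ with a parallelogram $P\subset2P_0$ that contains the centers of its squares and has $|P|\ges|P_0|$. In the coordinates $(u_1,u_2)$ of $P$,
\begin{equation}\label{nf}
g=\eta\big(\pm u_1^2\pm u_2^2+O(\lambda)\big)+\text{an affine function},
\end{equation}
where $\eta(P_0)\les\eta\le\eta(P_0)$. Moreover, one of the following holds.
\begin{enumerate}
\item[(A)] Both $u_1$ and $u_2$, regarded as linear forms, are separating.
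\item[(B)] The form $u_1$ is separating, and the Euclidean lengths of the sides parallel to the $u_1$-axis have sum $\les1$.
\end{enumerate}
\end{lem}

\begin{proof}
In the coordinates of $P_0$, cut $P_0$ into pieces of side $\lambda^{C_3}$, with $C_3$ large, and keep one piece of each leaf. Let $\xi$ be the center of one of its squares, and put $\Phi=D^2g_{P_0}(\xi)$. Then $\|\Phi\|\lesssim1$, and $|\det\Phi|\gtrsim\lambda^{C_0}$ by \eqref{Kconst}. Take $v$, $\ell$, $\ell'$ from Lemma \ref{sep} and put $\omega=\theta\lambda^{C_0+1}$. Note that $\|\ell\|\gtrsim\lambda^{C_0}$. We sort the leaves into two groups.

If $|\Phi(v,v)|\le\omega$, then $|\ell(v)|\lesssim\omega$ and hence $|\det(\ell,\ell')|\gtrsim\theta\lambda^{C_0}$. So all forms of norm $\les1$ are separating. We take the eigenvectors of $\Phi$ as axes. This will give (A).

If $|\Phi(v,v)|>\omega$, let $v'$ be a unit vector in $\ker\ell$. Then $|\Phi(v,v')|\lesssim\omega^{10}$ and $|\det(v,v')|\gtrsim\omega$. Computing $\det\Phi$ in this basis gives $|\Phi(v',v')|\gtrsim\omega^3$. We take $v$ and $v'$ as axes, so that $u_1$ is a multiple of $\ell$. This will give (B).

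In both cases we place the origin at $\xi$, and scale the axes so that the diagonal entries of $\Phi$ become $\pm2\lambda^{C_3}$. If $C_3$ is large, then the new unit square $P$ contains the chosen piece and lies in $2P_0$. The mixed term and the terms of higher degree are $O(\lambda^{C_3+1})$. So \eqref{nf} holds with $\eta=\lambda^{C_3}\eta(P_0)$.
\end{proof}

\section{A case analysis based on the shape of the leaves}\label{cases}

We prove \eqref{goal}, mostly by means of Lemma \ref{count}. Labels will record dyadic sizes, with the convention that $\sim$ means $\lesssim$ at the smallest allowed size. For a given $h$ and label, let $N$ be the number of $P$ that have an active tile, and let $G$ be the total area of the active tiles. The active tiles have bounded overlap, so $G\lesssim1$.

\bigskip

\textbf{Case 1.} The leaves have thickness $\les\delta$. This covers the flat leaves.

Let $a$ be their common area. Label $h$ according to $|h'|\sim r\ge\delta^{1/2}$ and $|\ell'_P(h')|\sim\beta\ge\delta$. Let $H$ be comparable to the $\delta^{1/2}$-neighborhood of the convex set
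$$\{z:\;|z|\lesssim r,\;|z|_P\lesssim1,\;|\ell'_P(z)|\lesssim\beta\},$$
and add the dyadic size of $|H|$ to the label. Then $|H|\les r\delta^{1/2}+\beta a$. By \eqref{flat},
\begin{equation}\label{small}
m_iD_i\lesssim\sup_h\frac{G|H|}\delta\les\sup_h\Big(\frac{Gr}{\delta^{1/2}}+\frac{G\beta a}\delta\Big).
\end{equation}
By \eqref{psi} the active tiles lie in $E(h,\eta')$ for some $\eta'$ with $\delta\le\eta'\les\delta$. So the first term is $\les\Tc$. The second term is $O(1)$ if $\beta=\delta$. Otherwise $N\les1/\beta$ and $G\lesssim Na$, so it is $\les a^2/\delta\les\Tc$.

\bigskip

In the remaining cases the leaves are curved, and we pass to the parallelograms from Lemma \ref{normal}. We may assume that they have comparable $\eta$, area $a$, diameter $d$ and width $w$. Put
$$\beta_0=\frac{C\delta^{1/2}}w,\qquad\alpha_0=\max\Big(\beta_0,\frac{\delta^{1/2}}{\eta^{1/2}}\Big),\qquad B=\frac{\alpha_0^2a^2}\delta,\qquad n=\frac{\alpha_0d}{\delta^{1/2}}.$$
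In the coordinates $u$, the squares have diameter at most $\beta_0$. After division by $\eta$, the caps have thickness $O(\alpha_0^2)$. Also $\alpha_0\les1$. Since $a\sim dw$,
\begin{equation}\label{id}
\frac{\alpha_0\beta_0a}\delta\sim n,\qquad\beta_0B\sim\alpha_0an,\qquad an\lesssim B,\qquad an=dB^{1/2}.
\end{equation}
Consider a $u$-square $c$ of side $\beta$, with $\alpha_0\le\beta\lesssim1$. Rescale it and use Theorem \ref{BD} to decouple into $u$-squares of side $\alpha_0$. Each of these holds $O(\alpha_0^2a/\delta)$ squares $q$. Together with \eqref{flat} this gives
\begin{equation}\label{square}
D(c)\les\delta\Big(\frac\beta{\alpha_0}\Big)^2\Big(\frac{\alpha_0^2a}\delta\Big)^2=\beta^2B.
\end{equation}
In particular $D(P)\les B$. When $\alpha_0\gtrsim1$, this follows directly from \eqref{flat}.

\bigskip

\textbf{Case 2.} We have $w\le\eta^{1/2}$ and $(\#\Pc)\,d\les1$.

Now $\alpha_0=\beta_0$, so $B\sim d^2$. Since $(\#\Pc)B\les1$, Cauchy--Schwarz in $P$ proves \eqref{goal}.

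\bigskip

\textbf{Case 3.} We have $w\ges\eta^{1/2}$. By Lemma \ref{sep}(c), this is the only case left.

Now $\alpha_0^2\eta\les\delta$. We may assume that $\alpha_0\ll1$, as otherwise Case 1 applies. It follows that
\begin{equation}\label{Bn}
B\les a^2/\eta\lesssim\Tc,\qquad n\les d/\eta^{1/2}.
\end{equation}
We need a version of \eqref{square} for long rectangles. The point is that the first term below does not grow with the length.

\begin{lem}\label{strip}
Let $c\subset CP$ be a rectangle with sides parallel to the $u$-axes, of $u$-lengths $\rho\ge\beta\ge\beta_0$. Then
$$D(c)\les\beta^2B+\rho\beta an.$$
\end{lem}

\begin{proof}
We use a recursion that multiplies the long side by $O(\lambda^{1/2})$ at each step, at the cost of a power of $\log\frac1\delta$. There are $O(1/\kappa)$ steps. A step may shear the coordinates by $O(\lambda)$, which preserves \eqref{nf}. Write $c=[0,\rho]\times[0,\beta]$ in the current coordinates $(x,y)$. Put $\sigma=\max(\beta,\alpha_0)$, and cut $c$ into \emph{planks} of size $\sigma\times\beta$.

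Each plank has $D\les\beta^2B$. This follows from \eqref{square} if $\sigma=\beta$, and from \eqref{flat} if $\sigma=\alpha_0$. It settles the lemma when $\rho\le\sigma/\lambda$.

Assume that $\rho>\sigma/\lambda$, and keep only every $C$th plank. Modulo affine functions, $g/\eta=A(x)+O(\rho\beta)$ on $c$, with $|A''|\sim1$. So \eqref{CF} applies to groups of planks of length $\sim(\rho\sigma)^{1/2}\le\lambda^{1/2}\rho$. Expand the squared modulus of each group by the Whitney decomposition, as in Proposition \ref{sq}.

Consider a Whitney pair of intervals of length $s\gtrsim\sigma$, and $h$ in the corresponding Fourier support. Along the line $y=0$, within distance $s$ of the pair, we have $|\psi_h|\lesssim s^2\eta$ and $|\partial_x\psi_h|\sim s\eta$. By Lemma \ref{osc}, these supports have bounded overlap for each $s$. So the Whitney pairs are controlled by the constants $D$ of rectangles of size $s\times\beta$, with $s\lesssim\lambda^{1/2}\rho$. The recursion takes care of these.

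We are left with $\|\sum_\pi|f_\pi|^2\|_2^2$, where $\pi$ ranges over the planks. Let $\ell_\pi(h')$ be the increment of $\psi_h/(2\sigma\eta)$ along the lower side of $\pi$. By \eqref{nf}, this form is within $O(\lambda)$ of $\pm h_x$. Lemma \ref{osc} gives
$$\sum_{\pi:\;h\in\Delta_\pi}|\ell_\pi(h')|\lesssim\sigma.$$
Apply Lemma \ref{count} with the labels $|\ell_\pi(h')|\sim\beta'$, $\beta_0\le\beta'\lesssim\sigma$, and with $H=\{|\ell_\pi|\lesssim\beta',\;|y|\lesssim\beta\}$. Each plank meets $O(\sigma/\beta')$ tiles, so
$$m_i\lesssim\rho/\beta'\;\text{ always},\qquad m_i\lesssim(\sigma/\beta')^2\;\text{ if }\beta'>\beta_0.$$

Suppose that $\sigma=\beta$. After a shear, the tiles are rectangles with long side $O(\beta)=O(\lambda\rho)$. The recursion bounds $D_i$ by $\beta'^2B+\beta\beta'an$. If $\beta'=\beta_0$, the second term dominates, by \eqref{id}. In either event, multiplying by $m_i$ gives $O(\beta^2B+\rho\beta an)$.

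Suppose that $\sigma=\alpha_0$. Then $D_i\lesssim(\beta\beta'a)^2/\delta$ by \eqref{flat}. For $\beta'>\beta_0$ this gives $m_iD_i\lesssim\beta^2B$. For $\beta'=\beta_0$ it gives $m_iD_i\lesssim\rho\beta a\cdot\alpha_0\beta_0a/\delta\sim\rho\beta an$.
\end{proof}

We can now apply Lemma \ref{count} to $\Pc$. We may assume that the longer Euclidean side is parallel to the same axis for all $P$. Write $u=u(h')$. There are two kinds of labels.

\medskip

\emph{Large differences.} Let $|u|\sim\alpha\ge C\alpha_0$ and $|u_1|\sim\beta\ge\beta_0$. We take $H=\{|u_1|\lesssim\beta,\;|u_2|\lesssim\alpha\}$. By \eqref{psi}, $|\psi_h|\lesssim\alpha^2\eta$ on the active tiles. By \eqref{nf}, the $u$-gradient of $\psi_h$ is almost constant and has size $\sim\alpha\eta$. Hence $G\lesssim N\alpha a$. The tiles have area $\sim\alpha\beta a$, so Lemma \ref{strip} gives
$$m_iD_i\les\sup_h\Big(\frac{G\beta B}{\alpha a}+Gn\Big).$$
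If $\beta=\beta_0$, the first term is dominated by the second, due to \eqref{id}. Otherwise $N\les1/\beta$, since $u_1$ is separating, and the first term is $\les B$. For the second term we distinguish three possibilities.

If (A) holds, or if $\beta\sim\alpha$, then $N\les1/\alpha$. Thus $Gn\les an\lesssim B$.

If (B) holds and the longer side is parallel to the $u_1$-axis, then $Nd\les1$. Thus $Gn\lesssim Nan=NdB^{1/2}\les B^{1/2}$.

Otherwise $\beta\ll\alpha$ and the longer side is parallel to the $u_2$-axis, so $|h'|\sim\alpha d$. The active tiles lie in $E(h,O(\alpha^2\eta))$ by \eqref{psi}. Thus
$$Gn\les\frac{G|h'|}{(\alpha^2\eta)^{1/2}}\lesssim\Tc.$$
In view of \eqref{Bn}, we get $m_iD_i\les\Tc$ each time.

\medskip

\emph{Small differences.} Let $|u|\sim\alpha$ with $\delta\le\alpha\lesssim\alpha_0$, let $|u_1|\sim\beta\ge\delta$, and let $|h'|\sim r\ge\delta^{1/2}$. We take $H$ comparable to the $\delta^{1/2}$-neighborhood of $\{|u_1|\lesssim\beta,\;|u_2|\lesssim\alpha\}\cap B(0,Cr)$, and add its dyadic area to the label. As in \eqref{small},
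$$m_iD_i\lesssim\sup_h\Big(\frac{Gr}{\delta^{1/2}}+\frac{G\alpha\beta a}\delta\Big).$$
The tiles have $u$-diameter $O(\alpha_0)$, so the active ones lie in $E(h,O(\alpha_0^2\eta))$. Since $\alpha_0^2\eta\les\delta$, the first term is $\les\Tc$. The second term is $O(1)$ if $\beta\lesssim\delta$. Otherwise $N\les1/\beta$. Moreover $|\psi_h|\lesssim\alpha_0^2\eta$ on the active tiles, while its gradient has size $\sim\alpha\eta$. Hence $G\lesssim Na\alpha_0^2/\alpha$, and the second term is $\les\alpha_0^2a^2/\delta=B\les\Tc$.

This proves \eqref{goal}, and with it Proposition \ref{poly} and Theorem \ref{main}.

\section{Perturbed cones and surfaces of revolution}

Shrinking a flat parallelogram or a vector $h$ by a fixed factor lowers its contribution to $T$ by at most a constant factor. So in proving upper bounds for $T$ we may work locally.

\begin{proof}[Proof of Corollary \ref{jet}]
We show that $T\lesssim1$. By compactness, for each small ball and each unit vector $v$ there are a unit vector $e$ and $j\in\{1,2\}$ such that $|\partial_e^j\partial_vg|\gtrsim1$ on the ball.

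A $\delta$-flat parallelogram contains a rectangle of comparable area, with sides $r\ge w$. Let $v$ be the direction of its long side. Take one finite difference of $g$ with step $\sim r$ along $v$, and $j$ differences with step $\sim w$ along $e$. The result is $O(\delta)$, and it has size $\gtrsim rw^j\gtrsim(rw)^2$. So $F\lesssim1$.

Next let $h'=rv$. On $E(h,\delta)$ the function $g(\xi+h')-g(\xi)-h_3$ is at most $\delta$ in absolute value, while its derivative $\partial_e^j$ has size $\gtrsim r$. The sublevel set estimate gives $|E(h,\delta)|\lesssim(\delta/r)^{1/2}$. So $L\lesssim1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rev}]
We work near a circle $|\xi|=r_0$. At the point $(r_0,0)$ we have $g_{11}=\gamma''$, $g_{12}=0$, $g_{22}=\gamma'/r_0$ and $g_{122}=\gamma''/r_0-\gamma'/r_0^2$. So the hypothesis of Corollary \ref{jet} holds unless $\gamma'(r_0)=\gamma''(r_0)=0$. The lower bound with $\nu=0$ comes from taking one point in each cap.

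Assume now that $\gamma-\gamma(r_0)$ vanishes to order $m\ge3$, and let $s$ denote the distance to the circle. There is a $\delta$-flat rectangle of dimensions $\sim\delta^{1/m}\times\delta^{1/(2m)}$ in $Q$. So $F\gtrsim\delta^{3/m-1}$.

Conversely, let $R$ be $\delta$-flat, and let $s_0$ be the maximum of $s$ on $R$. Then $R$ lies in a box of radial size $O(s_0)$ and tangential size $O(s_0^{1/2})$, so $|R|\lesssim s_0^{3/2}$. Since $|\xi|^2$ is a polynomial, a homothetic copy of $R$ of comparable size lies in $R\cap\{s\sim s_0\}$. Rescale the box to unit size and divide $g$ by $s_0^m$. In the region $s\sim s_0$, the resulting function has bounded derivatives of positive order and Hessian determinant of size $\sim1$. The previous proof applies with $j=1$, and gives $|R|\lesssim\delta s_0^{3/2-m}$. Therefore
$$\delta^{-1}|R|^2\lesssim\min(\delta^{-1}s_0^3,\;s_0^{3-m})\le\delta^{3/m-1}.$$

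Finally, let $E(h,\delta)$ be nonempty, with $h'=rv$. Along each line near the circle, $g$ has a derivative of order between $2$ and $2m$ that is bounded away from zero. Hence $r^{2m}\lesssim\delta$. So on each of the segments, $g$ is within $O(\delta)$ of its Taylor polynomial of degree $2m$, and Markov's inequality gives $|\partial_vg-h_3/r|\lesssim\delta/r$ on $E(h,\delta)$. Here $\partial_vg=\gamma'(|\xi|)\cos\vartheta$, where $\vartheta$ is the angle between $\xi$ and $v$. On the circle at distance $s$, this confines $\vartheta$ to a set of measure $O((\delta/(rs^{m-1}))^{1/2})$. It follows that
$$\frac{r|E(h,\delta)|}{\delta^{1/2}}\lesssim\frac{r\delta^{1/m}}{\delta^{1/2}}+\int_{\delta^{1/m}}^1s^{\frac{1-m}2}\,ds\lesssim\delta^{\frac12(\frac3m-1)}\log\frac1\delta.$$
Theorem \ref{main} now gives the result.
\end{proof}

\section{Final remarks}

Neither quantity can be dropped from Theorem \ref{main}. For the parabolic cylinder, $F\sim1$ and $L\sim\delta^{-1/2}$. For surfaces of revolution with $m>3$, the last proof shows that $F$ exceeds $L$ by a power of $\delta^{-1}$.

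The upper bound involves all scales $\eta\ge\delta$. So the theorem determines the exponent of $\Dec_p$, but it need not give matching bounds at each single $\delta$ when $T$ behaves irregularly.

The argument relies on $L^4$ orthogonality, and we have not treated higher dimensions. It also settles the range $p>4$ only in part. When \eqref{ideal} holds, interpolation with $L^\infty$ gives $\Dec_p\lesssim_\epsilon\delta^{-1+\frac3p-\epsilon}$, and a bump function on the $\delta$-neighborhood of $S$ shows that this is sharp. For the other surfaces we leave the following open.

\begin{qu}
Let $S$ be a real analytic surface for which \eqref{ideal} fails. What is the sharp exponent of $\Dec_p(Q,\delta)$ for $p>4$?
\end{qu}

\end{document}
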